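# Universal inference without loss of efficiency

Claude

*Autonomous unpublished manuscript*

**Abstract.** The split likelihood ratio confidence set of Wasserman, Ramdas and Balakrishnan is valid in finite samples without regularity conditions, but it is conservative. We remove the loss to first order. Our statistic uses the model only through likelihood evaluations at the observed data, keeps the threshold $1/\alpha$, and needs no conditions for validity. In regular models its confidence set coincides asymptotically with the classical likelihood ratio set, also with nuisance parameters. In a class of singular problems, including tests of the order of a multivariate Gaussian location mixture, it is asymptotically equivalent to the correctly calibrated likelihood ratio test. We also prove that no choice of estimator, split ratio or averaging over splits makes the original method efficient.

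## 1. Introduction

We observe $n$ i.i.d. variables and consider a family of densities $\{p_\theta:\theta\in\Theta\}$, $\Theta\subseteq\mathbb R^d$. Wasserman, Ramdas and Balakrishnan [1] fit a density $\hat p$ to the first half of the data and set
$$T(\theta)=\prod_{Y\in\text{second half}}\frac{\hat p(Y)}{p_\theta(Y)}.$$
They prove that $\{\theta:T(\theta)\le1/\alpha\}$ has coverage at least $1-\alpha$ in every model, and diameter $O_P(\sqrt{\log(1/\alpha)/n})$ in regular models. For a Gaussian mean in high dimension, its squared radius is about four times the classical one.

### Best previous results

- Dunn et al. [2] reduce the Gaussian factor from $4$ to about $3/2$ by repeated subsampling. Strieder and Drton [3] optimize the split ratio, and Ramdas and Manole [4] randomize the threshold. Tse and Davison [5] document a further loss from nuisance parameters.
- Takatsu [6] shows that in regular models the split set has limiting coverage at least $\Phi(\sqrt{2\log(1/\alpha)})$, which is $0.9928$ at $\alpha=0.05$. His correction has exact limiting coverage but gives up finite-sample validity.
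- For a contaminated normal model, Shi and Drton [7] show that the split test attains the classical detection rate. Its size tends to zero.
- For *means*, finite-sample sets with the exact Gaussian constant are known. See Romano and Wolf [8] and Martinez-Taboada and Ramdas [9] for bounded data, and Ramdas and Martinez-Taboada [10] for unbounded and vector data. Their validity requires a known range, sub-Gaussian bound or moment bound.

### What is new

We construct a statistic that is valid without regularity conditions (Theorem 1) and prove three things.

1. Under the assumptions of the diameter theorem of [1], at an interior parameter, its confidence set is asymptotically the Wilks set. The $O_P$ bound becomes a limit with the sharp constant, and nuisance parameters cost no more than they do classically (Theorem 2).
2. Efficiency persists in singular problems where the limit law is the supremum of an infinite-dimensional Gaussian process (Theorem 3). This includes testing the number of Gaussian components, the motivating example of [1], for known covariance and bounded means (Corollary 4).
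3. All split, cross-fitted, subsampled and randomized-threshold statistics obey a strictly larger lower bound (Theorem 5).

Exact tests can also be obtained by computing or simulating the law of a statistic under every null parameter, as in Dufour [11]. Like [1], we use neither this law nor any integral over the sample space.

### Sources of the ideas

Predictable plug-in likelihood ratios go back to Wald and to Robbins and Siegmund; see [1, §8]. Koning and van Meer [12] sequentialize a test through its Doob martingale. Tracking a Gaussian rejection probability is the principle behind [9, 10], and [10] also uses a $\sqrt n$ pilot, logarithmic slack and coarse localization. Here the Gaussian martingale is realized by moving a plug-in parameter inside a family of densities. Approximation errors then affect only power, so no bound on them has to be known.

## 2. The statistic

Fix $n\ge4$, $\alpha\in(0,1)$ and $\delta\in(0,1/4]$. The first $n_0=\lceil\sqrt n\rceil$ observations form a *pilot*. Call the others $Y_1,\dots,Y_N$, and put $L(\theta)=\prod_{i\le N}p_\theta(Y_i)$.

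Partition $\mathbb R^d$ into cubes of side $\delta^2/\sqrt N$. In each cube that meets $\Theta$, fix a *grid point* in $\Theta$. Write $\bar\theta$ for the grid point of the cube containing $\theta$.

The construction uses a family of densities $\{f_\eta:\eta\in H\}$, $H\subseteq\mathbb R^b$, a $b\times k$ matrix $A$ computed from an information estimate $\hat I$, and a function $\rho$ on $\mathbb R^k$. There are two designs.

**Design A: a confidence set for $D\theta$,** where $D$ is a $k\times d$ matrix of rank $k$. Take $H=\Theta$, $f_\theta=p_\theta$, and
$$A=\hat I^{-1}D^\top(D\hat I^{-1}D^\top)^{-1/2},\qquad \rho(x)=|x|.$$

**Design B: a test of the null family $\{p_\theta\}$** against departures toward given densities $g_1,g_2,\dots$. Let $J=\lfloor1/\delta\rfloor$ and
$$f_{(\theta,w)}=\Big(1-\sum_{j\le J}w_j\Big)p_\theta+\sum_{j\le J}w_jg_j,\qquad \theta\in\Theta,\quad w_j\ge0,\quad\sum_jw_j\le1.$$
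Identify vectors $\theta\in\mathbb R^d$ with $(\theta,0)$. From the blocks of $\hat I$ form $\hat\beta_j=\hat I_{\theta\theta}^{-1}\hat I_{\theta j}$ and $\hat\sigma_j^2=\hat I_{jj}-\hat I_{j\theta}\hat\beta_j$. Let $A$ have one column $(-\hat\beta_j,e_j)/\hat\sigma_j$ for each $j$ in $\mathcal J=\{j\le J:\hat\sigma_j\ge\delta\}$. Take $\rho(x)=\max_jx_j$.

For each grid point $\bar\theta$, do the following.

**Step 1.** Define finite differences and an information estimate by
$$\Delta_j=\log\frac{f_{\bar\theta+e_j/\sqrt N}}{f_{\bar\theta}}\quad(j\le b),\qquad \hat I=\frac N{n_0}\sum_{Y\in\text{pilot}}\Delta(Y)\Delta(Y)^\top .$$
Compute $A$ and $\Sigma=A^\top\hat IA$. The matrix $\Sigma$ has unit diagonal, and in Design A it is the identity.

**Step 2.** With $\operatorname{diag}\hat I$ the vector of diagonal entries, put
$$\xi=A^\top\Big(\Delta+\frac{\operatorname{diag}\hat I}{2N}\Big),\qquad X_i=\sum_{l\le i}\xi(Y_l),\qquad X_0=0.$$

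**Step 3.** Let $G\sim\mathcal N(0,\Sigma)$ and $\zeta\sim\mathcal N(0,\mathrm{Id}_k)$ be independent. Define $r$ by $\Pr\{\rho(G+\delta\zeta)>r\}=\alpha(1-3\delta)$. For $0\le t\le1$ set
$$V(t,x)=\alpha\delta+\Pr\{\rho(x+\sqrt{1-t}\,G+\delta\zeta)>r\},\qquad F=\log V.$$
Thus $V(0,0)=\alpha(1-2\delta)$.

**Step 4.** Set
$$\eta_i=\bar\theta+N^{-1/2}A\,\nabla_xF(i/N,X_i),\qquad Q_{\bar\theta}=\prod_{i=1}^Nf_{\eta_{i-1}}(Y_i).$$
If $\eta_i$ is undefined or lies outside $H$, use $\eta_i=\bar\theta$ instead.

Our statistic is
$$\boxed{\,U(\theta)=(1-\delta)\frac{Q_{\bar\theta}}{L(\theta)}+\delta\,T(\theta)\,}$$
with $U(\theta)=\infty$ if a denominator vanishes.

Near the truth, the first term turns out to be slightly above $1/\alpha$ on the classical rejection region and near zero off it. Markov's inequality loses almost nothing for such a variable. The second term excludes distant parameters.

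## 3. Results

Probabilities of nonmeasurable error events are understood as outer probabilities.

**Theorem 1 (validity).** In either design, for every family, every $n\ge4$ and every $\theta$, we have $\mathbb E_\theta U(\theta)\le1$. Hence
$$C_n=\{D\theta:\theta\in\Theta,\ U(\theta)\le1/\alpha\}$$
has coverage at least $1-\alpha$. The test $\Psi_n$ that rejects when $U(\theta)>1/\alpha$ for all $\theta\in\Theta$ has level $\alpha$.

*Proof.* Each $\eta_{i-1}$ depends only on the pilot and $Y_1,\dots,Y_{i-1}$. Given the pilot, $Q_{\bar\theta}$ is therefore a probability density in $(Y_1,\dots,Y_N)$, and $\mathbb E_\theta[Q_{\bar\theta}/L(\theta)]\le1$. Likewise $\mathbb E_\theta T(\theta)\le1$. Apply Markov's inequality. ∎

The same proof allows numerical error in Step 3. It also covers conditional likelihoods whose covariates follow an unknown adaptive rule, where the sampling law cannot be simulated. Since $U\ge\delta T$, every size or power guarantee for the split method at level $\alpha\delta$ is inherited.

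### Regular models

Write $P=P_{\theta^*}$, $p^*=p_{\theta^*}$, and $\|\cdot\|$ for the $L^2(P)$ norm.

**Assumption R.**

- $\Theta$ is compact, $\theta^*$ is an interior point, and $P_\theta\ne P$ for $\theta\ne\theta^*$.
- The family is differentiable in quadratic mean at $\theta^*$, with score $s$ and nonsingular information $I=Pss^\top$.
- $|\log p_\theta-\log p_{\theta'}|\le\ell\,|\theta-\theta'|$ on $\Theta$, with $\|\ell\|<\infty$.
- $\log T(\theta^*)=O_P(1)$.

The last condition holds when $\hat p$ comes from a $\sqrt n$-consistent estimator, by (5) below. So R follows from the assumptions in [1, §3] whenever $\theta^*$ is interior, as Wilks' theorem itself requires.

Let $m_u=\log(p_{\theta^*+u}/p^*)$. Under R we have $\|m_u-u^\top s\|=o(|u|)$ and $Pm_u=-\frac12u^\top Iu+o(|u|^2)$ [13, proof of Theorem 5.39]. Hence there is a nondecreasing function $\omega(t)\ge t$, with $\omega(0+)=0$, such that for small $u$ and $t$
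$$\|m_u-u^\top s\|\le|u|\,\omega(|u|),\qquad \big|Pm_u+\tfrac12u^\top Iu\big|\le|u|^2\omega(|u|),\qquad P|s|^2\mathbf 1\{|s|>1/t\}\le\omega(t).\tag{1}$$

Call $\delta=\delta_n\to0$ *slow* if $\omega(n^{-1/8})=O(\delta_n^C)$ for every $C$. Slow sequences always exist, for example $1/\log(1/\omega(n^{-1/8}))$ for large $n$. If $\omega(t)=O(t^\gamma)$ for some $\gamma>0$, the model-free choice
$$\delta_n=1/(4+\log n)\tag{2}$$
is slow. By Taylor's theorem, this is the case when the derivatives of $\log p_\theta$ of orders one to three are bounded near $\theta^*$ by a function in $L^3(P)$.

Let $L_n$ be the likelihood of all $n$ observations. The classical profile likelihood sets are
$$\mathcal W_n(c)=\Big\{D\theta:\ 2\log\frac{\sup_\Theta L_n}{L_n(\theta)}\le c\Big\}.$$
Let $c_{\alpha,k}$ be the upper $\alpha$-quantile of $\chi^2_k$.

**Theorem 2 (efficiency).** Assume R, and use Design A with any slow $\delta_n$. For every $\varepsilon\in(0,c_{\alpha,k})$,
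$$P\big\{\mathcal W_n(c_{\alpha,k}-\varepsilon)\subseteq C_n\subseteq\mathcal W_n(c_{\alpha,k}+\varepsilon)\big\}\to1.$$
The coverage of $C_n$ tends to exactly $1-\alpha$, and
$$\sqrt n\,\operatorname{diam}C_n\ \xrightarrow{P}\ 2\sqrt{c_{\alpha,k}\,\lambda_{\max}(DI^{-1}D^\top)}.$$

### Singular problems

Let $\sigma_jz_j$, with $\|z_j\|=1$ and $\sigma_j\ge0$, be the residual of $g_j/p^*-1$ after projection in $L^2(P)$ onto the coordinates of $s$. The function $z_j$ is defined only when $\sigma_j>0$, and suprema over $j$ refer to those indices.

**Assumption S.**

- There is a finite function $B\ge1$ in $L^9(P)$ such that $g_j\le Bp^*$ for all $j$. Near $\theta^*$, the map $\theta\mapsto p_\theta(y)$ is $C^3$, with $p_\theta\ge p^*/B$ and $|\partial_\theta^\nu p_\theta|\le Bp^*$ for $0\le|\nu|\le3$.
- The class $\{z_j\}$ is nonempty and $P$-Donsker.

Let $\mathbb G_n$ be the empirical process of the full sample and $\mathbb G$ its Gaussian limit. Put $\Gamma_n=\sup_j\mathbb G_nz_j$ and $\Gamma=\sup_j\mathbb Gz_j$. Let $r_\alpha$ be the upper $\alpha$-quantile of $\Gamma$. It depends on the unknown $P$.

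**Theorem 3.** Assume R and S, and use Design B with (2). Then
$$P\big\{\Psi_n\ne\mathbf 1\{\Gamma_n>r_\alpha\}\big\}\to0,\qquad P\{\Psi_n=1\}\to\alpha.$$

In many singular models, twice the log likelihood ratio equals $(\Gamma_n)_+^2+o_P(1)$ for suitable $g_j$ [14, 15]. We verify this, and all the assumptions, for mixtures.

Let $\varphi_\mu$ be the $\mathcal N(\mu,\mathrm{Id})$ density on $\mathbb R^{d_0}$, and let $K\subset\mathbb R^{d_0}$ be compact and convex. Let $\mathcal M_q$ be the set of mixtures of at most $q$ densities $\varphi_\mu$ with $\mu\in K$.

**Corollary 4.** Let $1\le k_0<k_1$ and $\alpha<1/2$. Test $\mathcal M_{k_0}$ against $\mathcal M_{k_1}$ by Design B with (2). Take $(g_j)$ with parameters dense in those of $\mathcal M_{k_1-k_0}$, and let $\hat p$ be a maximum likelihood estimator in $\mathcal M_{k_1}$. Then:

(a) The test has level $\alpha$ on all of $\mathcal M_{k_0}$, for every $n\ge4$.

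(b) If $p^*$ has exactly $k_0$ components, with means interior to $K$, then $P\{\Psi_n=1\}\to\alpha$ and
$$P\Big\{\Psi_n\ne\mathbf 1\Big\{2\log\frac{\sup_{\mathcal M_{k_1}}L_n}{\sup_{\mathcal M_{k_0}}L_n}>r_\alpha^2\Big\}\Big\}\to0.$$
Consequently the two tests have asymptotically equal power against every contiguous sequence of alternatives.

### A lower bound for the earlier methods

In the model $\mathcal N(\theta,\mathrm{Id}_d)$, every positive power of the reciprocal likelihood of a subsample is convex in $\theta$. So the split, cross-fit, $K$-fold, subsampled, all-splits and powered statistics are convex in $\theta$, for any estimator and any split ratio. The same holds for the prior-mixture and fixed-time running-MLE statistics of [1]. For a standard normal $\zeta\in\mathbb R^d$, put
$$r^+=\mathbb E\big[\,|\zeta|\ \big|\ |\zeta|^2>c_{\alpha,d}\big]>\sqrt{c_{\alpha,d}}.$$
Write $\mathbb B(a)$ for the centered ball of radius $a$.

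**Theorem 5.** In this model, let $E_n(\theta)\in[0,\infty)$ be a jointly measurable, possibly randomized statistic that is convex in $\theta\in\mathbb R^d$ and satisfies $\mathbb E_\theta E_n(\theta)\le1$. For every $0<r_0<r^+$,
$$\limsup_nP_0\Big\{\operatorname{vol}\{\theta:E_n(\theta)\le1/\alpha\}\le\operatorname{vol}\mathbb B(r_0/\sqrt n)\Big\}<1.$$
The same holds if the threshold is multiplied by an independent uniform variable on $[0,1]$, as in [4].

For $d=1$ and $\alpha=0.05$, the barrier is $r^+\approx2.34$, whereas Theorem 2 attains $1.96$. This corresponds to about 42% more observations.

## 4. Localization

Write $h=\sqrt N(\theta-\theta^*)$, $\bar h=\sqrt N(\bar\theta-\theta^*)$, $R=\delta^{-1/4}$ and $S=N^{-1/2}\sum_{i\le N}s(Y_i)$. Define
$$Z(\psi)=(DI^{-1}D^\top)^{-1/2}\big(DI^{-1}S-\sqrt N(\psi-D\theta^*)\big),\qquad \mathcal E(c)=\{\psi:|Z(\psi)|^2\le c\}.$$

**Lemma 6.** Assume R and let $\delta$ be slow.

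(i) With probability tending to one, $U(\theta)>1/\alpha$ for all $\theta$ with $|h|>R$.

(ii) For fixed $M$, $\sup_{|h|\le M}T(\theta)=O_P(1)$.

(iii) $\sup_{|h|\le R}|\log(L(\theta)/L(\bar\theta))|=o_P(\delta)$.

(iv) For $0<\varepsilon<c$, $P\{\mathcal E(c-\varepsilon)\subseteq\mathcal W_n(c)\subseteq\mathcal E(c+\varepsilon)\}\to1$.

*Proof.* Consider the full sample, the second half, or $Y_1,\dots,Y_N$. Denote its size by $n'$, its empirical process by $\mathbb G'$, and sums over it by $\sum'$.

For $0<\epsilon\le a$, the class $\{m_u-m_v:|u|,|v|\le a,\ |u-v|\le\epsilon\}$ has envelope $\epsilon\ell$. For $t\le a$ it is covered by $(Ca/t)^{2d}$ brackets of size $t\|\ell\|$. The expected supremum of an empirical process is at most a constant times the bracketing integral up to the norm of the envelope [13, Corollary 19.35]. Hence, over this class,
$$\mathbb E\sup|\mathbb G'(m_u-m_v)|\le C\epsilon\sqrt{\log(2a/\epsilon)}.\tag{3}$$

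By (1), continuity, compactness and identifiability, there is $\kappa>0$ with $Pm_u\le-\kappa|u|^2$ on $\Theta-\theta^*$. On a shell $a/2<|u|\le a$, the inequality $\sum'm_u>-\kappa n'|u|^2/2$ forces $\mathbb G'm_u\ge\kappa\sqrt{n'}a^2/8$. By (3), this happens somewhere on the shell with probability at most $C/(\sqrt{n'}a)$. Summing over dyadic shells gives
$$P\Big\{\exists u:\ |u|>M/\sqrt N,\ \ {\textstyle\sum'}m_u>-\kappa n'|u|^2/2\Big\}\le C/M.\tag{4}$$
Also, (1) and (3) give, for fixed $M$,
$$\sup_{|u|\le M/\sqrt N}\big|{\textstyle\sum'}m_u\big|=O_P(1).\tag{5}$$

On the second half, $\log T(\theta^*+u)=\log T(\theta^*)-\sum'm_u$. So (5) gives (ii). Since $R^2/\log(1/(\alpha\delta))\to\infty$, (4) with $M=R$ gives (i).

For (iii), the centered part of the log ratio is $O_P(\delta^2\sqrt{\log(1/\delta)})$ by (3). Its mean is $O(\delta^2R+R^2\omega(2R/\sqrt N))$ by (1). Both are of smaller order than $\delta$.

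For (iv), (1) gives $\log(L_n(\theta)/L_n(\theta^*))=h^\top S-\frac12h^\top Ih+o_P(1)$ for fixed $h$. By (1) and (3), this is uniform on bounded sets. Together with (4), it places the likelihood ratio set for $h$ between the ellipsoids $\{(h-I^{-1}S)^\top I(h-I^{-1}S)\le c\pm\varepsilon\}$ with probability tending to one. Their images under $h\mapsto D\theta$ are $\mathcal E(c\pm\varepsilon)$. ∎

## 5. The likelihood ratio tracks $V$

Call a deterministic sequence *moderate* if it is $O(\delta^{-C})$ for some $C$, and *negligible* if it is $O(\delta^C)$ for every $C$. The sequence $1/n$ is negligible. Positive powers and moderate multiples of negligible sequences are negligible. By Markov's inequality:

> (★) If moderately many nonnegative variables have uniformly negligible means, then their maximum is below a negligible sequence with probability tending to one.

We write $\approx$ for equality up to a uniformly negligible error, measured in $L^2(P)$ for functions. The dimensions $b$ and $k$ are moderate, so the choice of vector and matrix norms does not matter.

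Let $s^+$ be the score of $f_\eta$ at $\theta^*$. Put $I^+=Ps^+s^{+\top}$ and $S^+=N^{-1/2}\sum_{i\le N}s^+(Y_i)$. In Design A these are $s$, $I$ and $S$.

**Proposition 7.** Under the hypotheses of Theorem 2 or Theorem 3, there is a negligible $\epsilon_n$ such that, with probability tending to one, every grid point with $|\bar h|\le2R$ satisfies
$$|\hat I-I^+|\le\epsilon_n,\qquad |X_N-A^\top(S^+-I^+\bar h)|\le\epsilon_n,\qquad \Big|\log\frac{Q_{\bar\theta}}{L(\bar\theta)}-\log\frac{V(1,X_N)}{V(0,0)}\Big|\le\epsilon_n.$$

*Proof.* There are $O((R/\delta^2)^d)$ such grid points, a moderate number. All bounds below are uniform over them.

**(a) Local expansions.** Let $\lambda_v=\log(f_{\theta^*+v/\sqrt N}/p^*)$. We claim that $Ps^+=0$, that $P|s^+|^2$ is moderate, and that
$$\sqrt N\lambda_v\approx v^\top s^+,\qquad NP\lambda_v\approx-\tfrac12v^\top I^+v,\qquad P|s^+|^2\min(1,n^{-1/4}|s^+|)\approx0,\tag{6}$$
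uniformly over $v$ in any ball of moderate radius with $\theta^*+v/\sqrt N\in H$.

In Design A, this follows from (1), since eventually $|v|/\sqrt N\le n^{-1/8}$. For the last relation, split at $|s|=n^{1/8}$.

In Design B, take $\theta$ near $\theta^*$ and $\sum w_j\le1/2$. Then $f_\eta\ge p^*/(2B)$, and the partial derivatives of $f_\eta$ of orders one to three are bounded by $2Bp^*$. Those of $\log f_\eta$ are therefore bounded by $CB^3\in L^3(P)$. Differentiating $\int f_\eta=1$ twice gives $Ps^+=0$ and $P\nabla^2\log f_\eta=-I^+$ at $\theta^*$. By Taylor's theorem, the errors in the first two relations of (6) are at most $C|v|_1^2/\sqrt N$ and $C|v|_1^3/\sqrt N$. The third follows from $P|s^+|^3\le Cb^{3/2}$. These bounds also show that (2) is slow.

**(b) The pilot.** Since $\Delta_j=\lambda_{\bar h+e_j}-\lambda_{\bar h}$, (6) gives
$$\sqrt N\Delta\approx s^+,\qquad NP\Delta\approx-I^+\bar h-\tfrac12\operatorname{diag}I^+.\tag{7}$$
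Let $\tilde I$ be the pilot average of $s^+s^{+\top}$. Cauchy–Schwarz gives $\mathbb E|\hat I-\tilde I|\approx0$. Truncation gives, in Frobenius norm,
$$\mathbb E|\tilde I-I^+|\le\big(n_0^{-1}P|s^+|^4\mathbf 1\{|s^+|\le n^{1/4}\}\big)^{1/2}+2P|s^+|^2\mathbf 1\{|s^+|>n^{1/4}\}.$$
This is negligible by (6), because $n_0\ge\sqrt n$. Now (★) proves the first assertion.

Condition from now on on a pilot for which the first assertion holds. For large $n$, the matrix $A$ is defined and has moderate norm. In Design B this uses $\hat\sigma_j\ge\delta$ on $\mathcal J$, and $\mathcal J$ is nonempty because some $\sigma_j$ is positive.

**(c) The increments.** From (7),
$$\sqrt N\xi\approx A^\top s^+,\qquad NP\xi\approx-A^\top I^+\bar h,\qquad NP\xi\xi^\top\approx\Sigma.\tag{8}$$
Computing the mean and variance of an i.i.d. sum gives $\mathbb E|X_N-A^\top(S^+-I^+\bar h)|^2\approx0$. The second assertion follows from (★).

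Put $\chi(x)=\min(x^2,x^3)$ for $x\ge0$. Since $\chi(x+y)\le8\chi(x)+8y^2$, (6) and (8) give
$$NP\chi(|\xi|)\approx0.\tag{9}$$
For $a\in\mathbb R^k$ of moderate norm, with $a\ge0$ coordinatewise in Design B, the point $\bar\theta+Aa/\sqrt N$ lies in $H$ for large $n$. Define
$$\varrho_a=\lambda_{\bar h+Aa}-\lambda_{\bar h}-a^\top\xi+\frac{a^\top\Sigma a}{2N}.$$
By (6), $NP(\lambda_{\bar h+Aa}-\lambda_{\bar h})\approx-a^\top A^\top I^+\bar h-\frac12a^\top\Sigma a$. With (6) and (8) this yields, uniformly in $a$,
$$NP\varrho_a\approx0,\qquad NP\varrho_a^2\approx0.\tag{10}$$

**(d) The potential.** The function $V(1,\cdot)$ is a constant plus an indicator convolved with $\mathcal N(0,\delta^2\mathrm{Id})$. Its partial derivatives of order $j$ are bounded by $C_j\delta^{-j}$. Moreover $V(t,x)=\mathbb E\,V(1,x+\sqrt{1-t}\,G)$, so $\partial_tV=-\frac12\operatorname{tr}(\Sigma\nabla^2V)$.

Since $V\ge\alpha\delta$, all derivatives of $F$ in $(t,x)$ of orders one to three have a common moderate bound on $[0,1]\times\mathbb R^k$. Also
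$$\partial_tF+\tfrac12\operatorname{tr}(\Sigma\nabla^2F)+\tfrac12\nabla F^\top\Sigma\nabla F=0.\tag{11}$$
In Design B, $V$ is nondecreasing in each coordinate of $x$, so $\nabla F\ge0$. In both designs, therefore, the fallback in Step 4 is not used for large $n$.

**(e) Summation.** Let $a_i$ and $H_i$ be the gradient and Hessian of $F$ in $x$ at $((i-1)/N,X_{i-1})$. They are predictable. Write $\xi_i=\xi(Y_i)$. Taylor's theorem and (11) give
$$F\big(\tfrac iN,X_i\big)-F\big(\tfrac{i-1}N,X_{i-1}\big)=a_i^\top\xi_i-\frac{a_i^\top\Sigma a_i}{2N}+\tfrac12\operatorname{tr}\big[H_i(\xi_i\xi_i^\top-\Sigma/N)\big]+R_i.$$
Here $|R_i|\le M_n(N^{-2}+|\xi_i|/N+\chi(|\xi_i|))$ and $|H_i|\le M_n$ for a moderate $M_n$. Summing over $i$,
$$\log\frac{Q_{\bar\theta}}{L(\bar\theta)}-\log\frac{V(1,X_N)}{V(0,0)}=\sum_i\varrho_{a_i}(Y_i)-\tfrac12\sum_i\operatorname{tr}\big[H_i(\xi_i\xi_i^\top-\Sigma/N)\big]-\sum_iR_i.$$
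Each of the three sums has negligible $L^1$ norm.

- Subtract conditional means in the first sum and use orthogonality of martingale differences. Its norm is at most $N\sup_a|P\varrho_a|+(N\sup_aP\varrho_a^2)^{1/2}$. Apply (10).
- In the second, split $\xi_i\xi_i^\top$ according to whether $|\xi_i|\le1$, and center both parts. Bound the first part in $L^2$ and the other in $L^1$. The norm is at most
$$M_n\Big(|NP\xi\xi^\top-\Sigma|+\big(NP\chi(|\xi|)\big)^{1/2}+2NP\chi(|\xi|)\Big).$$
Apply (8) and (9).
- The third has norm at most $M_n(N^{-1}+P|\xi|+NP\chi(|\xi|))$. Apply (8) and (9).

A last application of (★) completes the proof. ∎

Combining Proposition 7 with Lemma 6(iii), we obtain, uniformly over $|h|\le R$,
$$\frac{Q_{\bar\theta}}{L(\theta)}=\frac{V(1,X_N)}{\alpha(1-2\delta)}\,e^{o_P(\delta)}.\tag{12}$$
Here and below, $V$, $X_N$ and $r$ are those of the grid point $\bar\theta$.

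In both designs $\rho$ is a maximum of linear forms $v^\top x$ with $|v|=1$. If $\rho(x)\ge r+\sqrt\delta$, a maximizing $v$ and Chebyshev's inequality give
$$V(1,x)\ge\Pr\{\delta\,v^\top\zeta>-\sqrt\delta\}\ge1-\delta/2.$$
Also $(1-\delta)(1-\delta/2)/(1-2\delta)\ge1+\delta/2$. So (12) and Lemma 6(i) show that, with probability tending to one, for all $\theta\in\Theta$,
$$U(\theta)\le1/\alpha\quad\Longrightarrow\quad|h|\le R\ \text{ and }\ \rho(X_N)<r+\sqrt\delta.\tag{13}$$

## 6. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Write $c=c_{\alpha,k}$. Here $r^2=(1+\delta^2)c_{\alpha(1-3\delta),k}\to c$. The matrix $A$ is a smooth function of $\hat I$ near $I$. So Proposition 7 gives $X_N=Z(D\theta)+o_P(1)$ uniformly over $|h|\le R$. By (13), $C_n\subseteq\mathcal E(c+\varepsilon)$ with probability tending to one.

Conversely, for $\psi\in\mathcal E(c-\varepsilon)$ take $\theta=\theta^*+D^\top(DD^\top)^{-1}(\psi-D\theta^*)$. Then $D\theta=\psi$ and $|h|=O_P(1)$, uniformly in $\psi$. In particular, all these $\theta$ lie in $\Theta$ with probability tending to one. Uniformly in $\psi$,
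$$V(1,X_N)\le\alpha\delta+\Pr\nolimits_\zeta\{\delta|\zeta|>r-|X_N|\}=o_P(1).$$
By (12) and Lemma 6(ii), $U(\theta)=o_P(1)$ uniformly. Thus $\mathcal E(c-\varepsilon)\subseteq C_n$ with probability tending to one.

Since $\varepsilon$ is arbitrary, Lemma 6(iv) gives the stated inclusions. The coverage limit follows from $Z(D\theta^*)\Rightarrow\mathcal N(0,\mathrm{Id}_k)$. The diameter limit follows from the formula for $\mathcal E(c)$ and $N/n\to1$. ∎

**Proof of Theorem 3.** The supremum of a bounded separable Gaussian process with mean zero and unit variances has no atoms [16, Theorem 2.1]. The distribution function of $\Gamma$ is also log-concave, by log-concavity of Gaussian measures. So it is continuous, and strictly increasing wherever its value is in $(0,1)$.

Work on the event of Proposition 7. All statements are uniform over its grid points. We have $\hat\sigma_j\approx\sigma_j$, so for large $n$
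$$\{j\le J:\sigma_j\ge2\delta\}\subseteq\mathcal J\subseteq\{j:\sigma_j\ge\delta/2\}.\tag{14}$$
The sets on the left increase to $\{j:\sigma_j>0\}$. For $j\in\mathcal J$, the corresponding column of $A$ differs negligibly from the coefficient vector that expresses $z_j$ in terms of $s^+$.

By the definition of $\hat\beta_j$, we have $A^\top\hat I\bar h=0$ exactly. Hence $A^\top I^+\bar h\approx0$, and the null parameter drops out of $X_N$:
$$\rho(X_N)=\max_{j\in\mathcal J}N^{-1/2}\sum_{i\le N}z_j(Y_i)+o_P(1)=\Gamma_n+o_P(1).$$
The last step uses the Donsker property twice. The pilot contributes $O_P(\sqrt{n_0/n})$ uniformly in $j$. Total boundedness and asymptotic equicontinuity, together with (14), allow $\mathcal J$ to be replaced by all indices.

Next, $\Sigma\approx(Pz_jz_l)_{j,l\in\mathcal J}$. The square root of a positive semidefinite matrix is $\frac12$-Hölder in operator norm. So $G$ can be coupled with $(\mathbb Gz_j)_{j\in\mathcal J}$ with negligible $L^2$ error. Also $\mathbb E|\delta\zeta|\le\delta\sqrt J\to0$. By (14), $\rho(G+\delta\zeta)\Rightarrow\Gamma$, and therefore $r\to r_\alpha$ uniformly.

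Now (13) gives $P\{\Psi_n=0,\ \Gamma_n>r_\alpha+\varepsilon\}\to0$ for every $\varepsilon>0$. Since $\Gamma_n\Rightarrow\Gamma$ and $\Gamma$ has no atoms,
$$P\{\Psi_n=0,\ \Gamma_n>r_\alpha\}\to0,\qquad P\{\Gamma_n>r_\alpha\}\to\alpha.$$
Theorem 1 gives $P\{\Psi_n=1\}\le\alpha$. Hence $P\{\Psi_n=1,\ \Gamma_n\le r_\alpha\}\to0$ as well. ∎

## 7. Gaussian mixtures: proof of Corollary 4

Part (a) is Theorem 1. For (b), the likelihood expansion below follows the method of Gassiat [14] and Liu and Shao [15]. We prove it in the form we need.

Parametrize $\mathcal M_{k_0}$ by $k_0-1$ weights and $k_0$ means. The smoothness and envelope conditions in R and S hold with $\ell=B=Ce^{C|y|}$. The functions $y^\nu e^{\mu^\top y}$ are linearly independent. Hence $I$ is nonsingular, and $p^*$ is represented only by its $k_0!$ relabellings.

Cover $\Theta$ by the closed Voronoi cells of these relabellings. Identifiability holds in each cell, and the $z_j$ do not depend on the labelling. So the proof of Theorem 3 applies to the finitely many cells simultaneously. It remains to check the Donsker property, the condition on $T(\theta^*)$, and the expansion of the likelihood ratio.

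**The Donsker property.** Let $\mathcal F$ consist of the functions of unit $L^2(P)$ norm of the form $\varphi_0E/p^*$, where
$$E(y)=\sum_{i\le k_0+k_1}(a_i+b_i^\top y)e^{x_i^\top y},\qquad x_i\in K.$$
This class contains every $z_j$, and the normalization of $f/p^*-1$ for every $f\in\mathcal M_{k_1}\setminus\{p^*\}$.

Put $|E|_*=\max_{|\nu|<2(k_0+k_1)}|\partial^\nu E(0)|$. For a complex unit vector $v$, the function $t\mapsto E(tv)$ is annihilated by $\prod_i(d/dt-x_i^\top v)^2$. This operator is monic with uniformly bounded coefficients. Gronwall's inequality gives
$$|E(y)|\le Ce^{C|y|}|E|_*\qquad(y\in\mathbb C^{d_0}).$$
By Montel's theorem, any sequence with $|E|_*=1$ has a subsequence converging locally uniformly to a nonzero entire function. Such a function cannot vanish on a real ball. So $\|\varphi_0E/p^*\|\ge c|E|_*$ for some $c>0$.

Thus $\mathcal F$ has envelope $Ce^{C|y|}$. Cauchy's estimates bound the Taylor coefficients of the corresponding functions $E$ by $|c_\nu|\le C^{|\nu|+1}/\nu!$. Gaussian moments give $\|y^\nu\varphi_0/p^*\|\le C^{|\nu|+1}\sqrt{\nu!}$. Hence
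$$\sum_\nu\sup_{\mathcal F}|c_\nu|\;\|y^\nu\varphi_0/p^*\|<\infty.$$
Truncating the Taylor series leaves a bounded finite-dimensional class. The tail of this sum bounds both the $L^2$ norm of an envelope of the remainder and the expected supremum of its empirical process. So $\mathcal F$ is Donsker and has finite $L^2$ bracketing numbers.

**The tangent cone.** Let
$$\mathcal T=\{h^\top s+az_j:h\in\mathbb R^d,\ a\ge0,\ \sigma_j>0\},\qquad\mathcal T_n=\{\sqrt n(f/p^*-1):f\in\mathcal M_{k_1}\}.$$
By density of the $g_j$, the closure $\bar{\mathcal T}$ equals the closure of $\{h^\top s+a(g/p^*-1):a\ge0,\ g\in\mathcal M_{k_1-k_0}\}$.

We claim that, on each ball of $L^2(P)$, the points of either set are within $o(1)$ of the other set, uniformly. In one direction, use the mixtures $(1-a/\sqrt n)p_{\theta^*+h/\sqrt n}+ag_j/\sqrt n$ and total boundedness of $\mathcal F$.

For the other direction, we show that every bounded sequence $\sqrt n(f_n/p^*-1)\in\mathcal T_n$ has a subsequence converging to a point of $\bar{\mathcal T}$. We may assume $f_n\ne p^*$. Write $f_n=\sum_{i\le k_1}w_i\varphi_{x_i}$ and $p^*=\sum_l\pi_l\varphi_{\mu_l}$. Pass to a subsequence along which all weights and atoms converge.

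Let cluster $l$ consist of the $n_l\ge1$ atoms tending to $\mu_l$. Let $W_l$ be its total weight, $\bar x_l$ its weighted mean, and $C_l=\sum w_i(x_i-\bar x_l)(x_i-\bar x_l)^\top$ its scatter matrix, which has rank at most $n_l-1$. Put
$$t_n=\sum_l\big(|W_l-\pi_l|+|\bar x_l-\mu_l|+\operatorname{tr}C_l\big)+\sum_{\text{other atoms}}w_i .$$
Expand each cluster about $\bar x_l$. Along a further subsequence, $(f_n/p^*-1)/t_n$ converges in $L^2(P)$ to
$$\frac1{p^*}\Big[\sum_l\Big(a_l\varphi_{\mu_l}+b_l^\top\nabla\varphi_{\mu_l}+\tfrac12\operatorname{tr}(C_l^\infty\nabla^2\varphi_{\mu_l})\Big)+\sum_{\text{other}}c_i\varphi_{x_i^\infty}\Big],\tag{15}$$
where derivatives are in the mean, $c_i\ge0$, and $C_l^\infty$ is positive semidefinite of rank at most $n_l-1$. The coefficients are not all zero. By linear independence (15) is nonzero, so $\sqrt n\,t_n$ is bounded.

Decompose each $C_l^\infty$ into rank-one terms $vv^\top$, and use
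$$\tfrac12v^\top\nabla^2\varphi_{\mu_l}v=\lim_{t\to0}t^{-2}\big(\varphi_{\mu_l+tv}-\varphi_{\mu_l}-t\,v^\top\nabla\varphi_{\mu_l}\big).$$
The rank-one terms and the other atoms number at most $k_1-k_0$ in total. As (15) has mean zero, it is a limit of functions $h^\top s+a(g/p^*-1)$ with $a\ge0$ and $g\in\mathcal M_{k_1-k_0}$. So it lies in the cone $\bar{\mathcal T}$, which proves the claim.

**The likelihood ratio.** Write $\tau=\sqrt n(f/p^*-1)=\|\tau\|e$, with $e\in\mathcal F$ and $Pe=0$. Let $P_n$ be the empirical measure. The inequality $\log(1+x)\le x-\frac12x_-^2$ gives
$$\sum\log(f/p^*)\le\|\tau\|\,\mathbb G_ne-\tfrac12\|\tau\|^2P_ne_-^2.$$
By total boundedness, $Pe_-^2$ is bounded away from zero over the centered members of $\mathcal F$. By finite bracketing, $P_ne_-^2$ and $P_ne^2$ converge uniformly. So the maximum likelihood estimator has $\|\tau\|=O_P(1)$.

Since the envelope is in $L^3(P)$, Taylor's theorem gives, uniformly over bounded $\|\tau\|$,
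$$2\sum\log(f/p^*)=2\mathbb G_n\tau-\|\tau\|^2+o_P(1).$$
Applying the bound on the estimator to the first half, and this expansion to the second half, gives $\log T(\theta^*)=O_P(1)$.

By the tangent cone claim and asymptotic equicontinuity,
$$2\sup_{f\in\mathcal M_{k_1}}\sum\log(f/p^*)=\sup_{\tau\in\mathcal T}\big(2\mathbb G_n\tau-\|\tau\|^2\big)+o_P(1)=S^\top I^{-1}S+(\Gamma_n)_+^2+o_P(1),$$
because each $z_j$ is orthogonal to $s$. The same supremum over $\mathcal M_{k_0}$ is $S^\top I^{-1}S+o_P(1)$, by the proof of Lemma 6(iv). The likelihood ratio statistic is therefore $(\Gamma_n)_+^2+o_P(1)$. Since $\alpha<1/2$, we have $r_\alpha>0$, and Theorem 3 gives (b). ∎

## 8. Proof of Theorem 5

Choose an annulus $\mathcal A=\{a<|x|\le b\}$ with
$$\beta:=\Pr\{\zeta\in\mathcal A\}>\alpha,\qquad \mathbb E[\,|\zeta|\mid\zeta\in\mathcal A]\ge r_0.$$
This is possible with $a$ slightly below $\sqrt{c_{\alpha,d}}$ and $b$ large. We claim that every convex $e:\mathbb R^d\to[0,\infty)$ with $\operatorname{vol}\{e\le1\}\le\operatorname{vol}\mathbb B(r_0)$ satisfies
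$$\mathbb E[e(\zeta);|\zeta|\le b]\ge\beta.\tag{16}$$

This is clear if $\inf e\ge1$. Otherwise $\{e\le1\}$ is convex, with nonempty interior and finite volume. It is therefore bounded, and so are all sublevel sets of $e$.

Let $v(y)$ be the radius of a ball with the same volume as $\{e\le y\}$. By the Brunn–Minkowski inequality, $v$ is concave on $(\inf e,\infty)$. It is also unbounded. So $v(y)\le r_0+\lambda(y-1)$ for some $\lambda>0$.

Among sets of a given volume, centered balls maximize the integral of a radially nonincreasing function. Hence
$$\Pr\{e(\zeta)>y,\ |\zeta|\le b\}\ge\Pr\{r_0+\lambda(y-1)<|\zeta|\le b\}$$
for $y>\inf e$. For $y<\inf e$ the inequality is trivial. Integrating over $y>0$ gives
$$\mathbb E[e(\zeta);|\zeta|\le b]\ge\mathbb E\Big[\Big(1+\frac{|\zeta|-r_0}\lambda\Big)_+;|\zeta|\le b\Big]\ge\mathbb E\Big[1+\frac{|\zeta|-r_0}\lambda;\zeta\in\mathcal A\Big]\ge\beta,$$
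which proves (16).

Let $z$ be $\sqrt n$ times the sample mean. Let $w$ collect the residuals and any auxiliary randomness. Under $\theta=h/\sqrt n$, the variable $z$ is $\mathcal N(h,\mathrm{Id})$ and is independent of $w$, whose law $\nu_n$ does not depend on $h$. Let $\mathcal G_n$ be the event in the theorem.

Integrate $\alpha\,\mathbb E_\theta E_n(\theta)\le\alpha$ over $|h|\le M+b$. For $(z,w)\in\mathcal G_n$ with $|z|\le M$, apply (16) to $e(x)=\alpha E_n((z+x)/\sqrt n)$. Fubini's theorem gives
$$\alpha\operatorname{vol}\mathbb B(M+b)\ge\beta\int_{|z|\le M}\nu_n\{w:(z,w)\in\mathcal G_n\}\,dz.$$
Suppose $P_0(\mathcal G_n)\to1$ along a subsequence. The density of $z$ is bounded below on $\mathbb B(M)$, so the integral tends to $\operatorname{vol}\mathbb B(M)$. Letting $M\to\infty$ gives $\alpha\ge\beta$, a contradiction.

Finally, suppose the randomized set satisfies the volume bound with probability tending to one along a subsequence. By independence, so does $\{E_n\le y/\alpha\}$ for each fixed $y<1$. For $y$ close to $1$, this contradicts the first part at level $\alpha/y$, because $r^+$ is continuous in the level. ∎

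The same integration, with $\mathbf 1\{\theta\notin C_n\}$ in place of $\alpha E_n(\theta)$, shows that the conclusion holds for *every* valid confidence set when $r_0<\sqrt{c_{\alpha,d}}$. In that case (16) holds with $\beta=\Pr\{r_0<|\zeta|\le b\}$, which exceeds $\alpha$ for large $b$. So the constant in Theorem 2 cannot be improved, already in the Gaussian model.

## 9. Scope

Validity is nonasymptotic. The efficiency statements are first-order limits in fixed dimension, and we make no claim of superiority at a particular sample size. Corollary 4 claims efficiency only for bounded means and at null densities with exactly $k_0$ components.

Like the split statistic, $U$ depends on the order of the data. The numerator $Q_{\bar\theta}$ is needed only on cubes that meet $\{T\le1/(\alpha\delta)\}$. Under R and (2) there are $O((\log n)^{9d/4})$ of these with probability tending to one, which is polylogarithmic in $n$ but exponential in $d$.
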